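\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathbb V}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Universality of the space of $L_p$ Fourier multipliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<p<\infty$, $p\ne2$. We show that the space of Fourier multipliers of $L_p(\R^n)$ contains a complemented copy of the dual of every separable Banach space. Hence it fails the approximation property and the reciprocal Dunford-Pettis property, and its isomorphic type depends neither on $p$ nor on $n$. The same holds on every second countable locally compact group with an infinite abelian subgroup.
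\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a locally compact group. A bounded operator on $L_p(G)$ is called a \emph{convolution operator} if it commutes with right translations. These operators form a Banach algebra $CV_p(G)$. For abelian $G$ it is commutative, and its elements are the \emph{Fourier multipliers} of $L_p(G)$.

For two exponents this space is well understood. The space $CV_1(G)$ consists of the finite Radon measures on $G$. If $G$ is abelian, then $CV_2(G)=L_\infty(\widehat G)$ is a $C(K)$ space. Both are Banach lattices with the approximation property. By \cite{gro}, both have the \emph{Dunford-Pettis property}, that is, weakly compact operators defined on them are completely continuous.

The converse implication defines the \emph{reciprocal Dunford-Pettis property}. Grothendieck \cite{gro} established it for $C(K)$ spaces, and Kalenda and Spurn\'y \cite{KS} strengthened his theorem to an inequality. Pfitzner \cite{pfitzner} showed that all $C^*$-algebras have even Pe\l czy\'nski's property (V), and this was quantified in \cite{krulisova}. In particular, $CV_2(G)$ has the reciprocal Dunford-Pettis property for every $G$.

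For $1<p<\infty$, $p\ne2$, no comparable description of multipliers is available (see \cite{hormander} for the basic theory). They form a dual space \cite{FT,herz}, and their subspaces with the Schur or the Radon-Nikod\'ym property were studied in \cite{LP}. As far as we know, it was not known whether $CV_p(\R)$ has the approximation property.

Here we determine this Banach space up to isomorphism. It is the universal dual space $C_\infty$ of Johnson \cite{johnson}, whatever the exponent $p\ne2$ and whatever the infinite second countable abelian group. So every separable reflexive space is isomorphic to a complemented space of Fourier multipliers, and all the properties listed above fail. In particular, we obtain a commutative counterpart of Szankowski's theorem \cite{szankowski} that $B(\ell_2)$ fails the approximation property.

The proof has two main parts. First, an arbitrary finite-dimensional norm is encoded by operators from an iterated $\ell_p$-sum into a Hilbert space. This part is related to Pisier's question on the cotype of $\ell_p\widehat\otimes_\pi\ell_2$, which is discussed in \cite{BNR} and was recently answered in \cite{cotype}. Those results are not used here. Second, these operators are simulated by convolutions on a finite abelian group. The simulation rests on an elementary fact: for $p\ne2$ the unit sphere of the predual of the multipliers contains a complex disc centered at $\delta_0$.

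\section{Preliminaries}

This section fixes the notation and collects the tools. All spaces are complex, $1<p<\infty$ and $\frac1p+\frac1q=1$. A \emph{Euclidean space} is a space $\ell_2(I)$ with $I$ finite. Direct sums and tensor products of Euclidean spaces are again considered as Euclidean spaces. We write $\ip xy=\sum_i x_iy_i$ for the bilinear pairing and $(x|y)=\ip x{\bar y}$ for the scalar product. The symbol $\E$ denotes the average over a finite set. Khintchine's inequalities for random signs $\eps_i$ are used in the form
$$\|a\|_2\le\sqrt3\,\E\Big|\sum_i\eps_ia_i\Big|,\qquad
\Big(\E\Big|\sum_i\eps_ia_i\Big|^q\Big)^{1/q}\le\sqrt q\,\|a\|_2\quad(q\ge2).$$

\subsection{Johnson's spaces}
Fix finite-dimensional spaces $X_1,X_2,\dots$ such that, for each $\eps>0$, every nonzero finite-dimensional space is $(1+\eps)$-isomorphic to infinitely many of them. Set
$$C_1=\Big(\bigoplus_j X_j\Big)_{\ell_1},\qquad C_\infty=\Big(\bigoplus_j X_j\Big)_{\ell_\infty}.$$
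Up to isomorphism these spaces do not depend on the sequence. In particular, $\ell_\infty(C_\infty)$ is isomorphic to $C_\infty$. By \cite{johnson}, the dual of any separable Banach space is isomorphic to a complemented subspace of $C_\infty$. So, for separable $X$, Pe\l czy\'nski's decomposition method gives
\begin{equation}\label{eq:decomp}
X^*\text{ contains a complemented copy of }C_\infty\ \Rightarrow\ X^*\text{ is isomorphic to }C_\infty.
\end{equation}

\subsection{Convolution operators}
A locally compact group $G$ carries a left Haar measure, and $\lambda(g)$ denotes the left translation by $g$ on $L_p(G)$. The space $CV_p(G)$ is weak$^*$ closed in $B(L_p(G))=(L_p(G)\widehat\otimes_\pi L_q(G))^*$. It contains the space $PM_p(G)$ of \emph{pseudomeasures}, which is the weak$^*$ closed span of $\lambda(G)$. The predual of $PM_p(G)$ is the \emph{Fig\`a-Talamanca--Herz algebra} $A_p(G)$, see \cite{herz}. If $G$ is second countable, then both $CV_p(G)$ and $PM_p(G)$ have separable preduals.

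\subsection{Kernels on discrete groups}
Let $\Gamma$ be a discrete abelian group. A \emph{kernel} on $\Gamma$ is a finitely supported function $K$ with values in a finite-dimensional normed space $Z$. Unless $Z$ is specified, kernels are scalar. We set
$$\|K\|_M=\sup\{\|K*f\|_{\ell_p(\Gamma;Z)}:f\in\ell_p(\Gamma),\ \|f\|_p\le1\}.$$
Functions on a subgroup are extended by zero, which does not change this norm. A scalar kernel has the same norm for $p$ as for $q$, by duality and reflection.

For finite $\Gamma$ let $M(\Gamma)$ be the space of scalar kernels. Let $A(\Gamma)$ be the space of functions on $\Gamma$ whose unit ball is the convex hull of
$$\{f*g:\|f\|_p=\|g\|_q=1\}.$$
We have $\ip k{f*g}=\ip{k*\check f}g$, where $\check f(x)=f(-x)$. Hence $M(\Gamma)$ and $A(\Gamma)$ are dual to each other. The definition also yields
\begin{equation}\label{eq:A}
\|w\|_A\le\|w\|_q,\qquad \|w\otimes w'\|_{A(\Gamma\times\Gamma')}\le\|w\|_{A(\Gamma)}\|w'\|_{A(\Gamma')}.
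\end{equation}
Every character $\chi=|\Gamma|^{-1}\chi*\chi$ has norm one in $A(\Gamma)$.

We need the following case of the transference principle \cite{CW}. If $\theta$ is a homomorphism of a discrete abelian group $\Gamma$ into a locally compact group $G$, then
\begin{equation}\label{eq:transf}
\Big\|\sum_{x\in\Gamma}k(x)\lambda(\theta x)\Big\|_{B(L_p(G))}\le\|k\|_M
\end{equation}
for any kernel $k$. By duality, any homomorphism $\pi:\Gamma\to\Gamma'$ of finite abelian groups satisfies
\begin{equation}\label{eq:pull}
\|w\circ\pi\|_{A(\Gamma)}\le\|w\|_{A(\Gamma')}.
\end{equation}

The next lemma moves kernels along arbitrary maps. The passage from $K$ to the matrix $(K(a+b))$ comes from Varopoulos' work on tensor algebras \cite{varopoulos}.

\begin{lemma}\label{lm-lift}
Let $\Gamma,\Gamma'$ be abelian groups, $\Gamma$ finite, and let $s,t:\Gamma\to\Gamma'$ be any maps. For a kernel $K:\Gamma\to Z$ set
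$$\widetilde K=\frac1{|\Gamma|}\sum_{a,b\in\Gamma}K(a+b)\,\delta_{s(a)+t(b)}.$$
Then $\|\widetilde K\|_M\le\|K\|_M$.
\end{lemma}

\begin{proof}
For $f\in\ell_p(\Gamma')$ and $y\in\Gamma'$ put $f_y(b)=f(y-t(-b))$, $b\in\Gamma$. Then $(\widetilde K*f)(x)=\E_a(K*f_{x-s(a)})(a)$. By Jensen's inequality and the substitution $y=x-s(a)$,
$$\|\widetilde K*f\|_p^p\le\sum_y\E_a\|(K*f_y)(a)\|^p\le\|K\|_M^p\sum_y\E_b|f_y(b)|^p=\|K\|_M^p\|f\|_p^p.\qedhere$$
\end{proof}

\subsection{Almost orthogonal isometries}
Consider a finite family $(J_\omega)_{\omega\in\Omega}$ of linear isometries from a Euclidean space $E_0$ into a Euclidean space $E_1$. We call it an \emph{$(M,\kappa)$-family} if $\|J_\omega^*J_{\omega'}\|\le\kappa$ for $\omega\ne\omega'$ and $\Omega$ splits into at most $M$ classes, in each of which the ranges are mutually orthogonal.

\begin{lemma}\label{lm-orth}
Let $p<2$, let $(J_\omega)$ be an $(M,\kappa)$-family and let $\eps\ge M\kappa^{2/p-1}$. For $y,y'\in\ell_p(\Omega;E_0)$ and $\zeta\in E_1$ we have
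\begin{gather}
\Big|\Big(\sum_\omega J_\omega y_\omega\Big|\sum_\omega J_\omega y'_\omega\Big)-\sum_\omega(y_\omega|y'_\omega)\Big|\le\eps\|y\|_p\|y'\|_p,\label{eq:orth1}\\
\sum_\omega\|J_\omega^*\zeta\|^2\le M\|\zeta\|^2,\qquad
\Big(\sum_\omega\|J_\omega^*\zeta\|^q\Big)^{1/q}\le\sqrt{1+\eps}\,\|\zeta\|.\label{eq:orth2}
\end{gather}
\end{lemma}

\begin{proof}
Set $Qy=\sum_\omega J_\omega y_\omega$. Bessel's inequality in each class gives the first part of \eqref{eq:orth2}. Hence $Q^*Q-I$ has norm at most $M$ on $\ell_2(\Omega;E_0)$. Its norm from $\ell_1(\Omega;E_0)$ to $\ell_\infty(\Omega;E_0)$ is at most $\kappa$. By interpolation, its norm from $\ell_p(\Omega;E_0)$ to $\ell_q(\Omega;E_0)$ is at most $\eps$, which is \eqref{eq:orth1}. In particular, $\|Qy\|^2\le(1+\eps)\|y\|_p^2$. The remaining inequality is dual to this one.
\end{proof}

\section{Main results}

The following theorem identifies the space of convolution operators.

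\begin{thm}\label{main-t}
Let $1<p<\infty$, $p\ne2$, and let $G$ be a locally compact group with an infinite abelian subgroup. Then $CV_p(G)$ and $PM_p(G)$ contain complemented copies of $C_\infty$, and $A_p(G)$ contains a complemented copy of $C_1$.

If $G$ is moreover second countable, then $CV_p(G)$ and $PM_p(G)$ are isomorphic to $C_\infty$.
\end{thm}

Thus the spaces of Fourier multipliers of $L_p(\R^n)$, $L_p(\T^n)$ and $\ell_p(\Z^n)$, for all $n$ and all $p\in(1,\infty)\setminus\{2\}$, are mutually isomorphic. The theorem also covers every group with an element of infinite order and, by \cite{zelmanov}, every infinite compact group.

\begin{cor}\label{main-c}
Let $p$ and $G$ be as in the first part of Theorem~\ref{main-t}.
\begin{itemize}
\item[(a)] The dual of every separable Banach space is isomorphic to a complemented subspace of $CV_p(G)$.
\item[(b)] $CV_p(G)$ fails the approximation property.
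\item[(c)] $CV_p(G)$ has neither the Dunford-Pettis property nor the reciprocal Dunford-Pettis property.
\item[(d)] Neither $CV_p(G)$ nor $A_p(G)$ is isomorphic to a complemented subspace of a Banach lattice.
\end{itemize}
\end{cor}

Indeed, (a) follows from Johnson's theorem, and it holds for $PM_p(G)$ as well. The other properties pass to complemented subspaces. For (b) we use Enflo's separable reflexive space without the approximation property \cite{enflo}, and for (c) the spaces $\ell_2$ and $\ell_1$. For (d) we use the Schatten class $S_4$, which is not isomorphic to a complemented subspace of a Banach lattice \cite{GL}. The claim about $A_p(G)$ follows by passing to duals.

Assertion (d) restricts the form which a characterization of multipliers can take. They cannot be described by a size condition on the coefficients of a linear expansion, in the way wavelets describe Besov spaces.

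Theorem~\ref{main-t} is deduced from a quantitative statement about finite groups. For $p\ne2$ set
$$\rho=\tfrac13\,|2^{1/p}-2^{1/q}|.$$

\begin{thm}\label{main-fin}
Let $1<p<\infty$, $p\ne2$, and let $r$ be a prime. For every finite-dimensional normed space $F$ there are $N$ and linear maps $\alpha:F\to M(\Z_r^N)$, $\beta:M(\Z_r^N)\to F$ such that $\beta\alpha$ is the identity of $F$ and
$$\|\alpha\|\,\|\beta\|\le 512\,\max(p,q)\,\rho^{-4}.$$
\end{thm}

Both theorems are proved in Section~\ref{sec-proof}. The main ingredients are Theorems~\ref{t-tensor} and~\ref{t-rep}. In Sections~\ref{sec-tensor}--\ref{sec-rep} we assume that $1<p<2$.

\section{Linear relations and averages of tensors}\label{sec-tensor}

Let $F$ be a subspace of $\ell_\infty^m$ and let $F^\perp$ be its annihilator for the bilinear pairing. To project onto a copy of $F$, one has to extend the $m$ coordinate functionals while keeping all the linear relations among them. In this section we do so in a space of operators.

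For a normed space $Y$ let $L_p^n(Y)$ be $Y^n$ with the norm $(\frac1n\sum_l\|y_l\|^p)^{1/p}$. Let $I$ be a finite set and $E$ a Euclidean space. An element $(y_1,\dots,y_n)$ of $L_p^n(\ell_p(I;E))$ is called \emph{simple} if each $y_l$ has norm at most one and vanishes outside one point of $I$.

\begin{thm}\label{t-tensor}
Let $m\ge2$ be a power of two and let $F\ne\{0\}$ be a subspace of $\ell_\infty^m$. There are a space $Z=L_p^n(\ell_p(I;E))$, a Euclidean space $H$, operators $T_\phi:Z\to H$ depending linearly on $\phi\in F$, and tensors $u_1,\dots,u_m\in Z\otimes H$ with the following properties.
\begin{itemize}
\item[(a)] Each $u_v$ is an average of tensors $y\otimes x$ such that $y$ is simple, $\|x\|=1$ and $\ip{T_\phi y}x=\phi(v)$ for all $\phi\in F$.
\item[(b)] $\sum_vc_vu_v=0$ for every $c\in F^\perp$.
\item[(c)] $\|T_\phi\|\le2\|\phi\|_\infty$ for every $\phi\in F$.
\end{itemize}
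\end{thm}

The cancellation in (b) is provided by the following lemma.

\begin{lemma}\label{lm-design}
For each $m$ there is $M$ with the following property. For any $\kappa>0$ there are a Euclidean space $E$ and an $(M,\kappa)$-family of isometries $J_\omega:\ell_2^m\to E$ with real matrices such that
$$\E_\omega\, J_\omega\xi\otimes J_\omega\xi'=0\quad\text{whenever }\ip\xi{\xi'}=0.$$
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the group of signed permutation matrices of order $m$ and let $M=|\mathcal G|$. Then
$$\E_g\,g\xi\otimes g\xi'=\frac{\ip\xi{\xi'}}m\sum_je_j\otimes e_j.$$
Rotate the standard basis of $\R^2$ by $M$ distinct angles from $[0,\frac\pi2)$ and take a high tensor power of each rotated basis. We obtain orthonormal bases $(b_{g,i})_{i=1}^d$, $g\in\mathcal G$, of some $\R^d$ such that $|\ip{b_{g,i}}{b_{g',i'}}|\le\kappa$ for $g\ne g'$.

For $\omega=(g,i)$ set $J_\omega\xi=g\xi\otimes b_{g,i}$. This is an $(M,\kappa)$-family. The tensor $\sum_ib_{g,i}\otimes b_{g,i}$ does not depend on $g$, so the required identity follows from the displayed one.
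\end{proof}

The operator $T_\phi$ will be an average of $n$ operators. Each of them may have norm of order $m$, but their mutual scalar products will be bounded by an absolute constant.

\begin{proof}[Proof of Theorem~\ref{t-tensor}]
Fix an integer $n\ge m^q$. Take $M$ from Lemma~\ref{lm-design} and choose $\kappa>0$ so small that
$$\eps:=M^n\kappa^{2/p-1}\le\frac1{M+1}.$$
Let $J_\omega:\ell_2^m\to E$, $\omega\in\Omega$, be the corresponding family.

Let $h_1,\dots,h_m\in\{-1,1\}^m$ be the rows of a Hadamard matrix. Products of vectors in $\C^m$ are taken coordinatewise. Let $P_s$ be the orthogonal projection of $\ell_2^m$ onto $h_sF$ and let $\nu=\dim F$. Define unit vectors
$$a_s(\omega)=\nu^{-1/2}\sum_{j=1}^mJ_\omega P_se_j\otimes e_j\in E\otimes\ell_2^m.$$
For a tuple $\tau=(\tau_j)$ of elements of $\Omega$ write $a_s(\tau)=\bigotimes_ja_s(\tau_j)$. We have $|(a_s(\omega)|a_s(\omega'))|\le\|J_{\omega'}^*J_\omega\|$. Therefore, for any $1\le i\le n$ and any Euclidean space $E'$, the maps
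\begin{equation}\label{eq:family}
(\zeta_s)_{s=1}^m\mapsto\big(\zeta_s\otimes\overline{a_s(\tau)}\big)_{s=1}^m,\qquad\tau\in\Omega^i,
\end{equation}
form an $(M^n,\kappa)$-family on $\bigoplus_sE'$.

For $\phi\in F$ set $\phi_s=m^{-1/2}h_s\phi$. Define $B_s:E\to E\otimes\ell_2^m$ by $B_s\zeta=\sqrt\nu\,\zeta\otimes\phi_s$. Since $P_s\phi_s=\phi_s$,
\begin{equation}\label{eq:Bs}
\ip{B_s\zeta}{a_s(\omega)}=\ip\zeta{J_\omega\phi_s},\qquad\zeta\in E,\ \omega\in\Omega.
\end{equation}
Put $I=\Omega^{n-1}$ and $H=\bigoplus_{s=1}^m(E\otimes\ell_2^m)^{\otimes n}$. For $l\le n$ define $T_l:\ell_p(I;E)\to H$ by
$$T_ly=\Big(\sum_{\tau\in I}B_sy(\tau)\otimes\overline{a_s(\tau)}\Big)_{s=1}^m.$$
Here $B_sy(\tau)$ is placed in the $l$-th position, and the factors of $\overline{a_s(\tau)}$ fill the other positions in their natural order. Finally, let
$$T_\phi(y_1,\dots,y_n)=\frac1n\sum_{l=1}^nT_ly_l.$$
This operator depends linearly on $\phi$.

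For $\sigma\in\Omega^n$ let $\sigma^l\in I$ be $\sigma$ with the $l$-th entry omitted. Set
$$y_v(\sigma)=\big(1_{\{\sigma^l\}}\,J_{\sigma_l}e_v\big)_{l=1}^n,\qquad
x_v(\sigma)=m^{-1/2}\big(h_s(v)a_s(\sigma)\big)_{s=1}^m$$
and $u_v=\E_\sigma\,y_v(\sigma)\otimes x_v(\sigma)$. Then $y_v(\sigma)$ is simple and $\|x_v(\sigma)\|=1$. By \eqref{eq:Bs}, for each $l$ we have
$$\ip{T_l(1_{\{\sigma^l\}}J_{\sigma_l}e_v)}{x_v(\sigma)}=m^{-1/2}\sum_sh_s(v)\phi_s(v)=\phi(v).$$
This proves (a).

Let $c\in F^\perp$. Consider the component of $\sum_vc_v\,y_v(\sigma)\otimes x_v(\sigma)$ indexed by $l\le n$, $\tau\in I$ and $s\le m$. It is zero unless $\sigma^l=\tau$, in which case it equals
$$m^{-1/2}J_{\sigma_l}(h_sc)\otimes a_s(\sigma_l)\otimes a_s(\tau).$$
The vector $h_sc$ annihilates $h_sF$, so $\ip{h_sc}{P_se_j}=0$ for all $j$. By Lemma~\ref{lm-design} the average over $\sigma_l$ vanishes. This proves (b).

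It remains to show (c). Assume $\|\phi\|_\infty\le1$. Then $\sum_s\|B_s\zeta\|^2=\nu\|\phi\|_2^2\|\zeta\|^2\le m^2\|\zeta\|^2$. Applying \eqref{eq:orth1} to the family \eqref{eq:family}, we get
\begin{equation}\label{eq:diag}
\|T_ly\|^2\le2m^2\|y\|_p^2.
\end{equation}
We claim that
\begin{equation}\label{eq:cross}
|(T_ly|T_{l'}y')|\le2\|y\|_p\|y'\|_p\qquad\text{for }l\ne l'.
\end{equation}
By symmetry we may take $l=1$, $l'=2$. For $\omega,\omega'\in\Omega$ and $\tau\in\Omega^{n-2}$ define vectors $V(\omega,\omega',\tau)$ and $V'(\omega,\omega',\tau)$ in $\ell_2^m$ by
$$V_s(\omega,\omega',\tau)=\ip{y(\omega',\tau)}{J_\omega\phi_s},\qquad
V'_s(\omega,\omega',\tau)=\ip{y'(\omega,\tau)}{J_{\omega'}\phi_s}.$$
The maps $J_\omega$ are real, and $\sum_s|\ip\xi{\phi_s}|^2=\|\xi\phi\|_2^2\le\|\xi\|_2^2$ for all $\xi\in\C^m$. Hence
\begin{equation}\label{eq:V}
\|V(\omega,\omega',\tau)\|\le\|J_\omega^*y(\omega',\tau)\|,\qquad
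\|V'(\omega,\omega',\tau)\|\le\|J_{\omega'}^*y'(\omega,\tau)\|.
\end{equation}
Using \eqref{eq:Bs} in the first two positions we obtain
$$(T_1y|T_2y')=\sum_{\tau,\tau'}\sum_{s,\omega,\omega'}V_s(\omega,\omega',\tau)\overline{V'_s(\omega,\omega',\tau')}\,\big(\overline{a_s(\tau)}\big|\overline{a_s(\tau')}\big).$$

By \eqref{eq:V} and the first part of \eqref{eq:orth2}, the norm of $V$ in $\ell_p(\Omega^{n-2};\ell_2(\Omega^2;\ell_2^m))$ is at most $\sqrt M\|y\|_p$. The same holds for $V'$ and $y'$. So \eqref{eq:orth1}, applied to \eqref{eq:family}, shows that the terms with $\tau\ne\tau'$ contribute at most $\eps M\|y\|_p\|y'\|_p$ in absolute value.

Now fix $\tau=\tau'$ and omit it from the notation. By H\"older's inequality, Minkowski's inequality (as $p\le q$), \eqref{eq:V} and the second part of \eqref{eq:orth2},
\begin{align*}
\sum_{\omega,\omega'}\|V\|\|V'\|
&\le\Big(\sum_{\omega'}\Big(\sum_\omega\|V\|^q\Big)^{\frac pq}\Big)^{\frac1p}\Big(\sum_{\omega'}\Big(\sum_\omega\|V'\|^p\Big)^{\frac qp}\Big)^{\frac1q}\\
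&\le\Big(\sum_{\omega'}\Big(\sum_\omega\|V\|^q\Big)^{\frac pq}\Big)^{\frac1p}\Big(\sum_{\omega}\Big(\sum_{\omega'}\|V'\|^q\Big)^{\frac pq}\Big)^{\frac1p}\\
&\le(1+\eps)\|y(\cdot,\tau)\|_p\|y'(\cdot,\tau)\|_p.
\end{align*}
Since $p\le2$, the sum of the last expression over $\tau$ is at most $(1+\eps)\|y\|_p\|y'\|_p$. As $\eps(M+1)\le1$, the claim \eqref{eq:cross} follows.

Finally, for $y=(y_1,\dots,y_n)\in Z$ the estimates \eqref{eq:diag} and \eqref{eq:cross} give
$$\|T_\phi y\|^2\le\frac{2m^2}{n^2}\sum_l\|y_l\|_p^2+\frac2{n^2}\Big(\sum_l\|y_l\|_p\Big)^2\le\big(2m^2n^{-2/q}+2\big)\|y\|_Z^2\le4\|y\|_Z^2.\qedhere$$
\end{proof}

\section{Kernels with quadratic phase}\label{sec-quad}

Fix a prime $r$. By an \emph{elementary group} we mean a group isomorphic to some $\Z_r^n$, and $\V=\bigcup_n\Z_r^n$ denotes the direct sum of countably many copies of $\Z_r$. In this section we construct two families of kernels.

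Both come from the same functions. Let $\F$ be a finite field of characteristic $r$, let $\psi$ be a nontrivial additive character of $\F$, and set $N=|\F|^2$. For $t\in\F\setminus\{0\}$ define
$$\gamma_t(x,y)=\psi(txy),\qquad(x,y)\in\F^2.$$
The translate of $\gamma_t$ by $(a,b)$ is a unimodular multiple of $\gamma_t(x,y)\psi(-t(bx+ay))$. So the translates of $N^{-1/2}\gamma_t$ form an orthonormal basis of $\ell_2(\F^2)$. Moreover, $|\sum_{x,y}\psi(txy+bx+ay)|=|\F|$ for $t\ne0$. Hence vectors from two different bases of this kind have scalar product of modulus $N^{-1/2}$.

The first family turns functions with values in a Euclidean space into scalar functions.

\begin{prop}\label{p-row}
For every $n$ there are an elementary group $\Gamma$, kernels $Y_1,\dots,Y_n$ on $\Gamma$ and $w_1,\dots,w_n\in A(\Gamma)$ such that $\ip{Y_i}{w_j}=\delta_{ij}$ and
$$\Big\|\sum_iY_i*g_i\Big\|_p\le2\|g\|_{\ell_p(\Gamma;\ell_2^n)},\qquad
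\Big\|\sum_i\xi_iw_i\Big\|_A\le4\sqrt q\,\|\xi\|_2$$
for all $g=(g_i):\Gamma\to\ell_2^n$ and $\xi\in\ell_2^n$.
\end{prop}

\begin{proof}
Take $\Gamma=\F^2$ with $\F$ large, and choose $t_1,\dots,t_n\in\F$ linearly independent over $\Z_r$. Put $Y_i=N^{-1/p}\gamma_{t_i}$. The translates of the functions $N^{-1/2}\gamma_{t_i}$, viewed as isometries from $\C$, form an $(n,N^{-1/2})$-family. By H\"older's inequality and \eqref{eq:orth1},
$$\Big\|\sum_iY_i*g_i\Big\|_p^2\le\Big\|\sum_iN^{-1/2}\gamma_{t_i}*g_i\Big\|_2^2
\le\|g\|_{\ell_2(\Gamma;\ell_2^n)}^2+nN^{\frac12-\frac1p}\|g\|_{\ell_p(\Gamma;\ell_p^n)}^2.$$
This is at most $(1+n^2N^{1/2-1/p})\|g\|^2_{\ell_p(\Gamma;\ell_2^n)}$, so the first inequality holds for large $N$.

Let $U=\{(x,y)\in\F^2:x\ne0\}$ and $w_i=N^{1/p}|U|^{-1}1_U\overline{\gamma_{t_i}}$. On $U$ the product $xy$ is uniformly distributed in $\F$. Thus $\gamma_{t_1},\dots,\gamma_{t_n}$ are independent unimodular random variables on $U$ with mean zero. This gives $\ip{Y_i}{w_j}=\delta_{ij}$. By symmetrization and Khintchine's inequality,
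$$\Big\|\sum_i\xi_iw_i\Big\|_q\le(N/|U|)^{1/p}\cdot2\sqrt q\,\|\xi\|_2\le4\sqrt q\,\|\xi\|_2.$$
We conclude by \eqref{eq:A}.
\end{proof}

The second family behaves like a sequence of disjoint band projections, although it consists of convolutions.

\begin{prop}\label{p-band}
There are finite subgroups $\Sigma_1\subset\Sigma_2\subset\dots$ of $\V$, kernels $D_n$ on $\Sigma_n$ and functions $d_n$ in the unit ball of $A(\Sigma_n)$ such that $\ip{D_n}{d_{n'}}=\delta_{nn'}$ and the following holds.
\begin{itemize}
\item[(a)] $\sum_n\|D_n*f\|_p^p\le2^p\|f\|_p^p$ for all $f\in\ell_p(\V)$.
\item[(b)] $\|\sum_nD_n\otimes k_n\|_M\le2\max_n\|k_n\|_M$ for any finite sequence of kernels $k_n$ on a discrete abelian group.
\end{itemize}
\end{prop}

\begin{proof}
We first construct two kernels. Fix $\eps>0$. On $\F^2$ let $a=N^{-1}1_{\F^2}$ and $h=N^{-1/p}\gamma_1$. Then
$$\|a*f\|_p\le N^{-1/q}\|f\|_1\le\|f\|_p,\qquad\|h*f\|_p\le\|f\|_2\le\|f\|_p.$$
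Let $\|f\|_p=1$. Write $f=f'+f''$, where $f'$ is the restriction of $f$ to the set $\{|f|^p>N^{-1/2}\}$. This set has at most $N^{1/2}$ points. So
$$\|a*f'\|_p\le N^{-1/(2q)},\qquad\|h*f''\|_p\le\|f''\|_2\le N^{-(2-p)/(4p)}.$$
Also $\|a*f''\|_p^p+\|h*f'\|_p^p\le1$. Hence, if $\F$ is large enough,
\begin{equation}\label{eq:split}
\|a*f\|_p^p+\|h*f\|_p^p\le(1+\eps)^p\|f\|_p^p\qquad\text{for all }f.
\end{equation}

Let $\chi_0,\chi_1$ be distinct characters of $\Z_r$. On $\F^2\times\Z_r$ set
$$Q_0=a\otimes r^{-1}\chi_0,\quad Q_1=h\otimes r^{-1}\chi_1,\quad
c_0=1_{\F^2}\otimes\overline{\chi_0},\quad c_1=N^{-1/q}\overline{\gamma_1}\otimes\overline{\chi_1}.$$
Then $\ip{Q_i}{c_j}=\delta_{ij}$, and $\|c_j\|_A\le1$ by \eqref{eq:A}. Convolution with $r^{-1}\chi_i$ is contractive, so \eqref{eq:split} holds for $Q_0,Q_1$ in place of $a,h$. Further,
$$\|r^{-1}\chi_0*g_0+r^{-1}\chi_1*g_1\|_p^p\le\|g_0\|_p^p+\|g_1\|_p^p,$$
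by interpolation between the exponents $1$ and $2$. Together with \eqref{eq:split} and Fubini's theorem, this yields
\begin{equation}\label{eq:max}
\|Q_0\otimes k_0+Q_1\otimes k_1\|_M\le(1+\eps)\max(\|k_0\|_M,\|k_1\|_M)
\end{equation}
for any kernels $k_0,k_1$ on another group.

Now choose $\eps_n>0$ with $\prod_n(1+\eps_n)\le2$, and let $Q_i^n,c_i^n$ be constructed for $\eps_n$. Let $\Sigma_n$ be the product of the first $n$ underlying groups, and set
$$D_n=Q_0^1\otimes\dots\otimes Q_0^{n-1}\otimes Q_1^n,\qquad d_n=c_0^1\otimes\dots\otimes c_0^{n-1}\otimes c_1^n.$$
If $n\ne n'$, the factor with index $\min(n,n')$ makes $\ip{D_n}{d_{n'}}$ vanish. Put $f_1=f$ and $f_{n+1}=Q_0^n*f_n$. Then
$$\|D_n*f\|_p^p+\|f_{n+1}\|_p^p\le(1+\eps_n)^p\|f_n\|_p^p,$$
and (a) follows by induction. The sum in (b) equals $S_1$, where $S_n=Q_1^n\otimes k_n+Q_0^n\otimes S_{n+1}$ and $S_n=0$ for large $n$. So (b) follows by repeated use of \eqref{eq:max}.
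\end{proof}

\section{Representing vectors by kernels}\label{sec-rep}

We keep the prime $r$. Let $Z$ be a finite-dimensional normed space and $S\subset Z$. A \emph{$C$-representation} of $(Z,S)$ consists of an elementary group $\Gamma$, a kernel $K:\Gamma\to Z$ and a linear map $W:Z\to A(\Gamma)$ such that
$$\|K\|_M\le C,\qquad\|Wy\|_A\le1\ \text{ for }y\in S,\qquad\ip K{Wy}=y\ \text{ for }y\in Z.$$
Here $\ip Kw=\sum_xw(x)K(x)$. By rescaling, only the product of the two bounds matters. The essential requirement is the linearity of $W$, since it will preserve the relations in Theorem~\ref{t-tensor}(b).

\begin{thm}\label{t-rep}
Let $Z=L_p^n(\ell_p(I;E))$, where $I$ is finite and $E$ is Euclidean. Let $S$ be the set of simple elements of $Z$. Then $(Z,S)$ has a $16\sqrt q\,\rho^{-4}$-representation.
\end{thm}

We start with the disc mentioned in the introduction. The way it is used, by extracting a coefficient from a bounded analytic family, is familiar from Pisier's theorem on $K$-convexity \cite{pisier}.

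\begin{lemma}\label{lm-disc}
If $z\in\C$ and $|z|\le\rho$, then $\|\delta_0+z\delta_1\|_{A(\Z_r)}\le1$.

Consequently, let $I,J$ be finite sets and let $e_i$, $e'_j$ be the standard generators of $\Z_r^I\times\Z_r^J$. Then
\begin{equation}\label{eq:bil}
\Big\|\sum_{i\in I,\,j\in J}a_ib_j\,\delta_{e_i+e'_j}\Big\|_A\le\rho^{-2}\qquad\text{whenever }|a_i|,|b_j|\le1.
\end{equation}
\end{lemma}

\begin{proof}
Let $|\zeta|=1$ and let $a,b>0$ satisfy $a+b=1$. The unit ball of $A(\Z_r)$ contains
$$(a^{\frac1p}\delta_0+\zeta b^{\frac1p}\delta_1)*(a^{\frac1q}\delta_0+\bar\zeta b^{\frac1q}\delta_{-1})
=\delta_0+\zeta a^{\frac1q}b^{\frac1p}\delta_1+\bar\zeta a^{\frac1p}b^{\frac1q}\delta_{-1}.$$
Set $s=2^{1/p}/3$ and $t=2^{1/q}/3$, so that $\rho=s-t$. Take first $a=\frac13$, and then $a=\frac23$ with $-\zeta$ in place of $\zeta$. We see that the ball contains
$$\delta_0+\zeta s\delta_1+\bar\zeta t\delta_{-1}\qquad\text{and}\qquad\delta_0-\zeta t\delta_1-\bar\zeta s\delta_{-1}.$$
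Their convex combination with weights $\frac s{s+t}$ and $\frac t{s+t}$ is $\delta_0+\zeta\rho\delta_1$. The first assertion follows by convexity.

By \eqref{eq:A}, for $\zeta,\zeta'\in\T$ the function
$$\bigotimes_{i\in I}(\delta_0+\zeta\rho a_i\delta_1)\otimes\bigotimes_{j\in J}(\delta_0+\zeta'\rho b_j\delta_1)$$
has norm at most one. Multiplying it by $\overline{\zeta\zeta'}$ and integrating over $\T^2$ we get \eqref{eq:bil}.
\end{proof}

The next three lemmas treat the three layers of $Z$. The first one is related to the presence of complemented Hilbert spaces in projective tensor products of $C(K)$ spaces, see \cite{CPV}.

\begin{lemma}\label{lm-hilbert}
The space $\ell_2^n$ with its unit ball has a $4\sqrt q\,\rho^{-2}$-representation.
\end{lemma}

\begin{proof}
Let $U$ be the set of those $u=(u_1,\dots,u_m)\in(\{-1,1\}^n)^m$ for which
$$\sum_{j=1}^m|\ip y{u_j}|^2\le2m\|y\|_2^2\qquad\text{for all }y\in\ell_2^n.$$
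By the law of large numbers we can fix $m$ such that $U$ contains at least half of all the tuples. Below, $\E$ is the average over $U$. For each $i$, the set $U$ is invariant under changing the sign of the $i$-th coordinate of all the $u_j$ simultaneously. Hence $\E\,\ip y{u_j}u_j=y$.

On $\Z_r^U\times\Z_r^m$ define
$$K=m^{-1/2}\sum_j\E\,u_j\,\delta_{e_u+e'_j},\qquad
Wy=m^{-1/2}\sum_j\sum_{u\in U}\ip y{u_j}\,\delta_{e_u+e'_j}.$$
Then $\ip K{Wy}=y$.

Let $k$ be a scalar kernel with $\|k\|_M\le1$ and write $k_{uj}=k(e_u+e'_j)$. By \eqref{eq:bil}, $\sum_u|\sum_j\eps_jk_{uj}|\le\rho^{-2}$ for all signs $\eps_j$. Averaging over the signs gives $\sum_u(\sum_j|k_{uj}|^2)^{1/2}\le\sqrt3\rho^{-2}$. The Cauchy--Schwarz inequality and the definition of $U$ now yield $|\ip k{Wy}|\le\sqrt6\rho^{-2}\|y\|_2$. Thus $\|W\|\le\sqrt6\rho^{-2}$.

To estimate $K$, fix $f$ and set $g_j(x)=\E\,f(x-e_u)u_j$. For $\xi_1,\dots,\xi_m\in\ell_2^n$, Khintchine's inequality and the size of $U$ give
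$$\Big(\E\Big|\sum_j\ip{\xi_j}{u_j}\Big|^q\Big)^{1/q}\le\sqrt{2q}\,\Big(\sum_j\|\xi_j\|_2^2\Big)^{1/2}.$$
By duality, $(\sum_j\|g_j(x)\|_2^2)^{1/2}\le\sqrt{2q}\,(\E|f(x-e_u)|^p)^{1/p}$. We have $K*f=m^{-1/2}\sum_j\delta_{e'_j}*g_j$. So two applications of H\"older's inequality show that
\begin{align*}
\|K*f\|_p&\le m^{-\frac12}\sum_j\|g_j\|_p\le m^{\frac1q-\frac12}\Big(\sum_x\sum_j\|g_j(x)\|_2^p\Big)^{\frac1p}\\
&\le\Big(\sum_x\Big(\sum_j\|g_j(x)\|_2^2\Big)^{\frac p2}\Big)^{\frac1p}\le\sqrt{2q}\,\|f\|_p.
\end{align*}
The product of the two bounds is less than $4\sqrt q\,\rho^{-2}$.
\end{proof}

\begin{lemma}\label{lm-point}
Suppose that $(Z,S)$ has a $C$-representation and that $I$ is a finite set. Then $\ell_p(I;Z)$ with the set $\{1_{\{i\}}y:i\in I,\ y\in S\}$ has a $2C$-representation.
\end{lemma}

\begin{proof}
Let $K,W$ be the given representation and let $I=\{1,\dots,n\}$. With the notation of Proposition~\ref{p-band} set
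$$K'=(D_i\otimes K)_{i\in I},\qquad W'\big((y_i)_{i\in I}\big)=\sum_id_i\otimes Wy_i.$$
Biorthogonality gives $\ip{K'}{W'y}=y$. The bound for $W'$ follows from \eqref{eq:A}, and $\|K'\|_M\le2C$ by Proposition~\ref{p-band}(a) and Fubini's theorem.
\end{proof}

\begin{lemma}\label{lm-power}
If $(Z,S)$ has a $C$-representation, then $(L_p^n(Z),S^n)$ has a $2\rho^{-2}C$-representation for every $n$.
\end{lemma}

\begin{proof}
Let $\Gamma,K,W$ be the given representation. Call a function $\sigma$ on a finite abelian group a \emph{state} if $\|\sigma\|_A\le1$ and $\sigma(0)=1$. We first express the functions $Wy$ by means of states.

Let $\|f\|_p=\|g\|_q=1$. Choose $f',g'$ with $\|f'\|_q=\|g'\|_p=1$ and $(f*f')(0)=(g'*g)(0)=1$. For $\zeta\in\T$ the function
$$\sigma_\zeta=\tfrac12\,(g'\otimes\delta_0+\zeta f\otimes\delta_1)*(g\otimes\delta_0+\bar\zeta f'\otimes\delta_{-1})$$
is a state on $\Gamma\times\Z_r$. Integrating against the normalized Haar measure of $\T$ we get
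$$(f*g)\otimes\delta_1=2\int_\T\bar\zeta\,\sigma_\zeta\,d\zeta.$$
States form a convex set. So, after replacing $\Gamma$, $K$, $Wy$ by $\Gamma\times\Z_r$, $K\otimes\delta_1$, $Wy\otimes\delta_1$, we may assume that for each $y\in S$
\begin{equation}\label{eq:states}
Wy=2\int_\T\bar\zeta\,\sigma_{y,\zeta}\,d\zeta,
\end{equation}
where the $\sigma_{y,\zeta}$ are states on $\Gamma$ depending continuously on $\zeta$.

Let $\Gamma'$ be the elementary group with independent generators $e_{l,a}$ and $e'_{l,a}$, where $1\le l\le n$ and $a\in\Gamma$. Define
$$K_l=\frac1{|\Gamma|}\sum_{a,b}K(a+b)\,\delta_{e_{l,a}+e'_{l,b}},\qquad
\Phi(w_1,\dots,w_n)=\sum_{l,a,b}w_l(a+b)\,\delta_{e_{l,a}+e'_{l,b}}.$$
Put $K'=(K_1,\dots,K_n)$ and $W'(y_1,\dots,y_n)=\Phi(Wy_1,\dots,Wy_n)$. We have $\ip{K_l}{\Phi(w_1,\dots,w_n)}=\ip K{w_l}$, so $\ip{K'}{W'y}=y$. By Lemma~\ref{lm-lift}, $\|K_l\|_M\le C$ for each $l$. The norm of $L_p^n(Z)$ is an average, hence $\|K'\|_M\le C$.

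It remains to estimate $W'$. Let $D$ be the set of all the points $e_{l,a}+e'_{l,b}$. Its indicator is the average of the functions
$$\sum_{l,a,l',b}\eps_l\eps_{l'}\,\delta_{e_{l,a}+e'_{l',b}}$$
over all choices of signs. So $\|1_D\|_A\le\rho^{-2}$ by \eqref{eq:bil}. Since $\Gamma$ is elementary, there is a homomorphism $\pi:\Gamma'\to\Gamma^n$ sending both $e_{l,a}$ and $e'_{l,a}$ to the element $a$ of the $l$-th factor. If $\sigma_1,\dots,\sigma_n$ are states on $\Gamma$, then
$$\Phi(\sigma_1,\dots,\sigma_n)(x)=1_D(x)\,(\sigma_1\otimes\dots\otimes\sigma_n)(\pi x),\qquad x\in\Gamma',$$
because $\sigma_l(0)=1$ for all $l$. By \eqref{eq:A} and by \eqref{eq:pull} for the homomorphism $x\mapsto(x,\pi x)$, this function has norm at most $\rho^{-2}$. As $\Phi$ is linear on $A(\Gamma)^n$, \eqref{eq:states} gives $\|W'y\|_A\le2\rho^{-2}$ for $y\in S^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-rep}]
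Apply Lemmas~\ref{lm-hilbert}, \ref{lm-point} and~\ref{lm-power} in this order.
\end{proof}

\section{Proof of Theorems~\ref{main-t} and~\ref{main-fin}}\label{sec-proof}

We can now combine the three preceding sections.

\begin{proof}[Proof of Theorem~\ref{main-fin}]
The norm of $M(\Gamma)$ is the same for $p$ and for $q$, so we may assume $p<2$. Any finite-dimensional space is $2$-isomorphic to a subspace of some $\ell_\infty^m$, where $m\ge2$ is a power of two. Hence it suffices to obtain the constant $256\,q\rho^{-4}$ for a nonzero subspace $F\subset\ell_\infty^m$.

Take $Z$, $H$, $T_\phi$ and $u_v$ from Theorem~\ref{t-tensor}. Let $\Gamma,K,W$ be the representation of $Z$ given by Theorem~\ref{t-rep}. Let $Y_i,w_i$ be given by Proposition~\ref{p-row} for the dimension of $H$, on a group $\Gamma'$. On the elementary group $\Gamma'\times\Gamma$ define
$$\alpha\phi=\sum_iY_i\otimes(T_\phi K)_i,$$
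where $(T_\phi K)_i$ is the $i$-th coordinate of the kernel $T_\phi\circ K:\Gamma\to H$. To convolve with $\alpha\phi$, one convolves with $K$ in the second variable, applies $T_\phi$ pointwise, and then applies $g\mapsto\sum_iY_i*g_i$ in the first variable. Therefore
$$\|\alpha\phi\|_M\le2\|T_\phi\|\|K\|_M\le64\sqrt q\,\rho^{-4}\|\phi\|_\infty.$$

Define a linear map $\Psi:Z\otimes H\to A(\Gamma'\times\Gamma)$ by
$$\Psi(y\otimes x)=\Big(\sum_ix_iw_i\Big)\otimes Wy.$$
Then $\ip{\alpha\phi}{\Psi(y\otimes x)}=\ip{T_\phi y}x$. If $y$ is simple and $\|x\|=1$, then $\|\Psi(y\otimes x)\|_A\le4\sqrt q$. So Theorem~\ref{t-tensor}(a) gives
$$\ip{\alpha\phi}{\Psi u_v}=\phi(v),\qquad\|\Psi u_v\|_A\le4\sqrt q.$$
Set $\beta k=(\ip k{\Psi u_v})_{v=1}^m$. By Theorem~\ref{t-tensor}(b), this vector is annihilated by $F^\perp$, so it belongs to $F$. Thus $\beta$ is a left inverse of $\alpha$ and $\|\beta\|\le4\sqrt q$.
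\end{proof}

The next lemma carries kernels from $\V$ to the group $G$. It holds for every $p\in(1,\infty)$.

\begin{lemma}\label{lm-group}
Let $G$ be a locally compact group with an infinite abelian subgroup. Then there are a prime $r$, a linear map $\Lambda$ from the kernels on $\V=\bigcup_n\Z_r^n$ into the span of $\lambda(G)$, and weak$^*$ continuous operators $\Pi_n:B(L_p(G))\to M(\Z_r^n)$ such that
$$\|\Lambda k\|\le\|k\|_M,\qquad\|\Pi_n\|\le2,\qquad\Pi_n\Lambda k=k\ \text{ if $k$ is supported in }\Z_r^n.$$
\end{lemma}

\begin{proof}
Let $G_0$ be an infinite abelian subgroup. Suppose first that it has elements of infinite order or of arbitrarily large finite orders. Take $r=2$. Let $\widetilde\V=\bigcup_n\Z^n$ and let $\pi:\widetilde\V\to\V$ be reduction modulo $2$. For a kernel $k$ on $\V$ set
$$\widetilde k(x)=2^{-\sum_j|x_j|}\,k(\pi x)\quad\text{if all }x_j\in\{-1,0,1\},$$
and $\widetilde k(x)=0$ otherwise. Then $\sum_{\pi x=a}\widetilde k(x)=k(a)$. Moreover, $\|\widetilde k\|_M\le\|k\|_M$. This is Lemma~\ref{lm-lift} for the section $s:\Z_2^n\to\{0,1\}^n$ and $t=-s$.

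With $L_j=2\cdot4^j$, consider the following boxes in $\Z^n$:
$$B_n=\prod_{j\le n}[1,L_j],\qquad B'_n=\prod_{j\le n}[0,L_j+1],\qquad B''_n=\prod_{j\le n}[-1,L_j+2].$$
Then $|B'_n|\le2|B_n|$. Each of $B_n$, $B'_n$ is mapped by $\pi$ onto $\Z_2^n$ with fibers of equal size.

We choose inductively a homomorphism $\theta:\widetilde\V\to G_0$ which is injective on every $B''_n$. It is enough that the image $g$ of the $n$-th generator satisfy $g^t\notin\theta(B''_{n-1}-B''_{n-1})$ for $1\le t\le L_n+3$, where $B_0''=\{0\}$. In a cyclic group an element has at most $t$ roots of order $t$. So any sufficiently large cyclic subgroup of $G_0$ contains such a $g$.

Suppose next that the orders of the elements of $G_0$ are bounded. By Pr\"ufer's theorem, $G_0$ is a direct sum of cyclic groups. Hence, for some prime $r$, there is an injective homomorphism $\theta:\V\to G_0$. In this case let $\widetilde\V=\V$, let $\pi$ be the identity, and put $\widetilde k=k$ and $B_n=B'_n=B''_n=\Z_r^n$.

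In both cases set $\Lambda k=\sum_x\widetilde k(x)\lambda(\theta x)$. Then $\|\Lambda k\|\le\|k\|_M$ by \eqref{eq:transf}. Fix $n$ and a compact neighborhood $O$ of the unit such that the sets $\theta(x)O$, $x\in B''_n$, are disjoint. Define $J:\ell_p(\Z_r^n)\to L_p(G)$ and $J':\ell_q(\Z_r^n)\to L_q(G)$ by
$$Jf=\sum_{x\in B'_n}f(\pi x)1_{\theta(x)O},\qquad J'g=\sum_{y\in B_n}g(\pi y)1_{\theta(y)O}.$$
Let $c=|O||B_n|r^{-n}$, where $|O|$ is the Haar measure of $O$. Then $\|J\|\|J'\|\le2c$.

If $k$ is supported in $\Z_r^n$, then $B_n-\operatorname{supp}\widetilde k\subset B'_n$ and $B'_n+\operatorname{supp}\widetilde k\subset B''_n$. Consequently
$$\int_G(\Lambda k)(Jf)\cdot J'g=|O|\sum_{y\in B_n}g(\pi y)\sum_x\widetilde k(x)f(\pi y-\pi x)=c\,\ip{k*f}g.$$
For $T\in B(L_p(G))$, average the conjugates of the operator $c^{-1}(J')^*TJ$ by the translations of $\Z_r^n$. The result is a convolution operator, and we let $\Pi_nT$ be its kernel. Then $\Pi_n$ has the required properties.
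\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-t}]
Let $\mathcal X$ be $CV_p(G)$ or $PM_p(G)$, and take $r,\Lambda,\Pi_n$ from Lemma~\ref{lm-group}. Let $D_n,d_n$ be given by Proposition~\ref{p-band} for the exponent $\min(p,q)$. We use only biorthogonality, the bound on $d_n$ and assertion (b), which are symmetric in $p$ and $q$.

Let $(F_n)$ be a sequence in which each of the spaces $X_j$ occurs infinitely often. By Theorem~\ref{main-fin} there are a constant $C$, finite subgroups $\Gamma_n\subset\V$ and maps $\alpha_n:F_n\to M(\Gamma_n)$ with left inverses $\beta_n$ such that $\|\alpha_n\|\le1$ and $\|\beta_n\|\le C$. For $\phi\in F_n$ and a kernel $k$ on $\V\times\V$ set
$$a_n\phi=D_n\otimes\alpha_n\phi,\qquad b_nk=\beta_n\Big(\sum_xd_n(x)\,k(x,\cdot)|_{\Gamma_n}\Big).$$
Then $\|b_nk\|\le C\|k\|_M$, by \eqref{eq:A} and duality. The map $b_na_n$ is the identity, and $b_na_{n'}=0$ for $n\ne n'$.

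Identify $\V\times\V$ with $\V$. By Proposition~\ref{p-band}(b), the formula
$$U\big((\phi_n)_n\big)=\sum_n\Lambda a_n\phi_n$$
defines an operator of norm at most $2$ from $(\bigoplus F_n)_{c_0}$ to $\mathcal X$. Since $\mathcal X$ is a dual space, $U$ extends to a weak$^*$ continuous operator on the bidual $(\bigoplus F_n)_{\ell_\infty}$.

For each $n$ choose $N(n)$ such that all the kernels in $a_1F_1,\dots,a_nF_n$ are supported in $\Z_r^{N(n)}$. Put $R_n=b_n\Pi_{N(n)}:\mathcal X\to F_n$. This operator is weak$^*$ continuous and $\|R_n\|\le2C$. The composition $R_nU$ vanishes on $F_1,\dots,F_{n-1}$ and is the identity on $F_n$. It is weak$^*$ continuous and has finite rank, so its norm on $(\bigoplus_{i\ge N}F_i)_{\ell_\infty}$ tends to zero as $N\to\infty$.

Hence we can find $n_1<n_2<\dots$ such that $F_{n_j}=X_j$ and $R_{n_j}U$ has norm at most $\frac12$ on $(\bigoplus_{i\ge n_{j+1}}F_i)_{\ell_\infty}$. Let $U_0$ be the restriction of $U$ to $(\bigoplus_jF_{n_j})_{\ell_\infty}=C_\infty$, and let $R=(R_{n_j})_j:\mathcal X\to C_\infty$. Then
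$$\|RU_0-I\|\le\tfrac12.$$
So $RU_0$ is invertible, and $U_0(RU_0)^{-1}R$ projects $\mathcal X$ onto a copy of $C_\infty$.

Both $U_0$ and $R$ are adjoint operators. Therefore the predual of $\mathcal X$ contains a complemented copy of $(\bigoplus X_j^*)_{\ell_1}$, which is isomorphic to $C_1$. The last assertion of the theorem follows from \eqref{eq:decomp}.
\end{proof}

\section{Final remarks and open questions}

The failure of the approximation property alone has a shorter proof, which avoids Section~\ref{sec-tensor}. Apply the construction from the proof of Theorem~\ref{main-fin} to all operators on $Z=H=\ell_2^n$, using Lemma~\ref{lm-hilbert}. It shows that the spaces $B(\ell_2^n)$ are uniformly isomorphic to uniformly complemented subspaces of the spaces $M(\Z_r^N)$. The proof of Theorem~\ref{main-t} then gives a complemented copy of $(\bigoplus B(\ell_2^n))_{\ell_\infty}$, and hence of $B(\ell_2)$. So \cite{szankowski} applies.

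The constant in Theorem~\ref{main-fin} is of order $|p-2|^{-4}$ near $p=2$. As the size of the group is not restricted, it is not clear that any growth is necessary.

\begin{question}
Does Theorem~\ref{main-fin} hold with the constant $1+\eps$ for every $\eps>0$?
\end{question}

The abelian subgroup is used only in Lemma~\ref{lm-group}. Some infinite discrete torsion groups have no infinite abelian subgroup, and our method says nothing about them.

\begin{question}
Let $p\ne2$. Is $CV_p(G)$ isomorphic to $C_\infty$ for every countably infinite discrete group $G$?
\end{question}

Finally, $C_\infty$ has many preduals, so Theorem~\ref{main-t} does not classify the algebras $A_p(G)$. It shows only that each of them contains all finite-dimensional spaces as uniformly complemented subspaces.

\begin{question}
Let $1<p_1<p_2<2$. Are the Banach spaces $A_{p_1}(\R)$ and $A_{p_2}(\R)$ isomorphic?
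\end{question}

\end{document}
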